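# Order-detection and gluing for knot manifolds of tunnel number one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boyer and Clay showed that gluing two knot manifolds so as to match order-detected slopes gives a left-orderable fundamental group. They conjectured that the converse holds, and that weakly order-detected slopes are order-detected. We prove both conjectures for hyperbolic knot manifolds of tunnel number one. They follow from a strengthening of the Boyer–Clay cofinality theorem: if the group of such a manifold has one left-order that is not boundary-cofinal, then all but finitely many Dehn fillings have left-orderable group, and every slope is order-detected.

## 1. Introduction

The L-space conjecture [BGW, Ju] predicts which irreducible 3-manifolds have left-orderable fundamental group. For a manifold split along a torus, Boyer and Clay [BC0, BC] approach it by recording how left-orders on the two sides behave on that torus.

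A *knot manifold* $M$ is a compact, connected, orientable, irreducible 3-manifold whose boundary is an incompressible torus. Write $G=\pi_1(M)$ and $P=\pi_1(\partial M)$, and let $\mathcal S(M)$ be the circle of slopes. A left-order on $G$ divides $P\otimes\mathbb R$ into a positive and a negative half-plane, and it *weakly order-detects* the slope of the dividing line. It *order-detects* that slope if all its conjugates determine the same one. This gives sets
$$\mathcal D_{ord}(M)\subseteq\mathcal D^{wk}_{ord}(M)\subseteq \mathcal S(M).$$
The order is *boundary-cofinal* if $P$ is unbounded above and below.

The two main results of [BC] are the following. We use the numbering of the arXiv version.

- **Gluing** [BC, Theorem 1.3]. If $f:\partial M_1\to\partial M_2$ matches an order-detected slope with an order-detected slope, then $\pi_1(M_1\cup_fM_2)$ is left-orderable.
- **Cofinality** [BC, Theorem 1.7]. If some left-order on $G$ is not boundary-cofinal, then $\mathcal D^{wk}_{ord}(M)=\mathcal S(M)$.

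Boyer and Clay conjecture that $\mathcal D_{ord}(M)=\mathcal D^{wk}_{ord}(M)$, and that the gluing theorem has a converse [BC, Conjectures 1.1 and 1.5]. The difficulty lies with orders that are not boundary-cofinal. The cofinality theorem varies the slope by changing the order inside a convex subgroup. That change has no effect on most conjugates of $P$, and controlling all of them requires new actions on the line.

We construct such actions when $M$ has *tunnel number one*, that is, when $M$ is a genus two handlebody with one 2-handle attached. Exteriors of two-bridge knots and of $(1,1)$-knots are examples.

**Theorem 1.1.** *Let $M$ be a hyperbolic knot manifold of tunnel number one. If some left-order on $\pi_1(M)$ is not boundary-cofinal, then $\pi_1(M(\alpha))$ is left-orderable for all but finitely many rational slopes $\alpha$, and $\mathcal D_{ord}(M)=\mathcal S(M)$.*

This settles the first conjecture for these manifolds.

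**Theorem 1.2.** *If $M$ is a hyperbolic knot manifold of tunnel number one, then $\mathcal D_{ord}(M)=\mathcal D^{wk}_{ord}(M)$.*

It also weakens the hypothesis of the gluing theorem and supplies its converse.

**Theorem 1.3.** *Let $W=M_1\cup_fM_2$, where $M_1$ is a hyperbolic knot manifold of tunnel number one and $M_2$ is any knot manifold.*

(1) *If $\pi_1(M_1)$ has a left-order that is not boundary-cofinal, then $\pi_1(W)$ is left-orderable for every $f$.*

(2) *Suppose that $M_2$ is also hyperbolic of tunnel number one or, more generally, that $\mathcal D_{ord}(M_2)=\mathcal D^{wk}_{ord}(M_2)$. Then the following are equivalent:*

- *$\pi_1(W)$ is left-orderable;*
- *$f$ matches two weakly order-detected slopes;*
- *$f$ matches two order-detected slopes.*

The hypothesis of Theorem 1.1 can often be checked directly.

**Corollary 1.4.** *Let $K\subset S^3$ be a hyperbolic knot of tunnel number one. If its Alexander polynomial has a positive real root, or its group is bi-orderable, then all but finitely many surgeries on $K$ have left-orderable fundamental group.*

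We do not prove the two conjectures for all knot manifolds. Remark 5.3 identifies the step that is missing for hyperbolic manifolds of higher tunnel number. For those we prove the following.

**Proposition 1.5.** *If $M_1,M_2$ are hyperbolic knot manifolds whose groups both have left-orders that are not boundary-cofinal, then $\pi_1(M_1\cup_fM_2)$ is left-orderable for every $f$. Consequently, a hyperbolic knot manifold $M$ satisfies $\mathcal D_{ord}(M)=\mathcal D^{wk}_{ord}(M)$ if and only if the converse of the gluing theorem holds for all the manifolds $M\cup_fM$.*

Clay and Lu [CL1, CL2] extended the gluing and cofinality theorems to manifolds with several boundary tori, and they record the converse as open in [CL1]. Our proof passes from an order to foliations and back again, and it borrows several ideas.

- The first passage is closest to Li's construction of taut foliations from left-orders in Heegaard genus two [Li2]. It is a Morse-theoretic argument in the style of [BB].
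- The second passage is Theorem 4.1, which we prove as a tool. The idea of zipping together branches of a leaf space is due to Zung [Zu].
- The attracting solid tori of §4 come from Bowden [Bo] and Kazez–Roberts [KR].
- The final ordering uses the sign count of Dicks and Šunić [DS]. Hall [Ha] has used a count of this kind to order the cusps of veering triangulations.

### Organisation of the paper

Section 2 relates boundary-cofinality to relative convexity. Section 3 gives a left-orderability criterion in terms of actions on non-Hausdorff 1-manifolds, and §4 obtains such actions from foliations. In §5 we foliate the Dehn fillings of $M$. The results above are deduced in §6.

## 2. Relatively convex subgroups

A subgroup $K\le H$ is *relatively convex* if $H/K$ has an $H$-invariant total order. This relation is transitive, by ordering lexicographically. We use two results of Antolín, Dicks and Šunić.

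**(A)** [ADS, Theorem 5 and Remark 6]. Suppose that every subgroup $H'\neq K$ of $H$ generated by $K$ and finitely many other elements has a surjection to $\mathbb Z$ that kills $K$. Then $K$ is relatively convex in $H$.

**(B)** [ADS, Theorem 17]. If $K$ is relatively convex in two left-orderable groups $G_1$ and $G_2$, then $G_1*_KG_2$ is left-orderable.

**Lemma 2.1.** *Let $H$ be a subgroup of infinite index in $\pi_1(N)$.*

(1) *If $N$ is a closed orientable hyperbolic 3-manifold, then the trivial subgroup and every maximal cyclic subgroup of $H$ are relatively convex in $H$.*

(2) *If $N$ is a hyperbolic knot manifold and $P\le H$, then $P$ is relatively convex in $H$.*

*Proof.* Let $K$ be the subgroup in question and let $H'$ be as in (A). The cover of $N$ corresponding to $H'$ is non-compact and has an irreducible compact core $C$. In case (2) we choose $C$ to contain the boundary torus that carries $P$ [McC]. The boundary $\partial C$ is non-empty and contains no spheres, and $b_1(C)$ is at least its total genus. It therefore suffices to show that this total exceeds the rank of $K$.

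This is clear when $K$ is trivial. Otherwise $H'$ is non-abelian, so every torus in $\partial C$ is incompressible. In case (1) there is no such torus, and the total is at least 2. In case (2), $\partial C$ contains a torus. If it consisted entirely of tori, each would cut off a cusp and the cover would have finite volume. Hence the total is at least 3. ∎

**Proposition 2.2.** *For a hyperbolic knot manifold, some left-order on $G$ fails to be boundary-cofinal if and only if $P$ is relatively convex in $G$.*

*Proof.* By [BC, Proposition 6.2], such an order exists if and only if $G$ has an orientation-preserving action on $\mathbb R$, with no global fixed point, in which $P$ fixes a point. The stabiliser $H$ of that point is a proper relatively convex subgroup. It has infinite index, because a finite orbit would be a single point. Lemma 2.1(2) and transitivity show that $P$ is relatively convex in $G$.

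Conversely, $G$ is left-orderable [BRW, Theorem 1.1]. A lexicographic order built from $G/P$ has $P$ as a proper convex subgroup, so it is not boundary-cofinal. ∎

## 3. Thin actions on 1-manifolds

Throughout this section, $\Gamma$ is the fundamental group of a closed orientable hyperbolic 3-manifold. Each non-trivial element lies in a unique maximal cyclic subgroup, and that subgroup is its own normaliser.

### 3.1. Generalities

Our 1-manifolds are oriented and second countable, but need not be Hausdorff or connected. All maps and actions preserve orientation. An action is *thin* if every point stabiliser is cyclic or trivial, and the points with non-trivial stabiliser form a meagre set.

Let $\Lambda$ be a simply connected 1-manifold. Immersed intervals in $\Lambda$ are embedded, and they define a partial order. Every point $x$ separates $\Lambda$ into an upper and a lower component. Let $\Lambda^+(x)$ be the union of $x$ and the upper component.

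Declare $x$ and $y$ related if $(a,x)=(a,y)$ for some $a$ below both. An equivalence class with at least two points is an *upward cataclysm*. Its points are pairwise incomparable and have the same points below them. *Downward cataclysms* are defined symmetrically. Any two non-separated points lie in a common cataclysm.

**Theorem 3.1.** *Suppose that $\Gamma$ acts thinly on a simply connected 1-manifold $\Lambda$, and that for each $x\in\Lambda$ there is $g\in\Gamma$ with $gx>x$. Then $\Gamma$ is left-orderable.*

The aim is to order each cataclysm invariantly. This is impossible if some element permutes finitely many of its points cyclically. We remove that obstruction by folding branches together in a generic way.

### 3.2. Generic gluings

**Lemma 3.2.** *Let $\Gamma$ act thinly on a 1-manifold $\Lambda$, possibly with boundary. For $1\le j\le k$, let $\delta_j\neq1$, and let $\phi_j:J_j\to J'_j$ be a $\delta_j$-equivariant homeomorphism between $\delta_j$-invariant intervals of $\Lambda$. Then there are $\delta_j$-equivariant homeomorphisms $\psi_j:J_j\to J'_j$, equal to $\phi_j$ on the fixed points of $\delta_j$, such that the equivalence relation generated by*
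$$gp\sim g\psi_j(p)\qquad(g\in\Gamma,\ p\in J_j)$$
*has the following properties.*

(a) *The stabiliser of every class is cyclic or trivial.*

(b) *The union of the classes with non-trivial stabiliser is meagre.*

*Proof.* Call $p\in J_j$ *free* if $\delta_jp\ne p$. The allowed tuples $\psi=(\psi_j)$ form a Polish space: it is a product of spaces of equivariant homeomorphisms, one for each maximal interval of free points. Given finitely many small intervals of free points whose $\delta_j$-translates are disjoint, we may alter $\psi$ on each of them independently. We show that a generic $\psi$ works.

For each $[g,p]\in\Gamma\times_{\langle\delta_j\rangle}J_j$, join $gp$ to $g\psi_j(p)$ by an edge. Call the edge free if $p$ is free. The classes are the components of this graph, and $\Gamma$ acts freely on the free edges.

Let $Z$ be the set of points with non-trivial stabiliser. The ends of a non-free edge are fixed by a common non-trivial element. So in a component of the graph formed by $Z$ and the non-free edges, all point stabilisers lie in one maximal cyclic subgroup. The stabiliser of the component normalises this subgroup and is therefore cyclic.

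Collapse each of these components to a *marked* vertex, and divide by $\Gamma$. The stabiliser of a class is generated by one cyclic group for each marked vertex, together with one element for each independent cycle, in the corresponding component of the quotient graph. Thus (a) holds unless the quotient graph contains one of the following:

(i) a path with distinct edges and unmarked interior vertices, whose ends are marked and possibly equal;

(ii) an unmarked cycle, joined to a marked vertex by an arc with unmarked interior;

(iii) a finite connected unmarked graph of first Betti number 2.

Lifting these configurations gives two equations in a point $p$, respectively
$$gp=p,\ \ g'w(p)=w(p);\qquad gp=p,\ \ w(p)=p;\qquad w_1(p)=p,\ \ w_2(p)=p.$$
Here $g,g'\ne1$, and the words are compositions of group elements and the maps $\psi_j^{\pm1}$. In each case the second word uses some edge exactly once, and that edge does not occur in the first equation. In case (iii) the first word has such a private edge too.

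Fix the words. Confine each edge to a compact interval from a countable basis, with neighbourhoods whose $\delta_j$-translates are disjoint. Take these intervals so small that all the points involved lie in prescribed charts. There are countably many such choices. For each one, the set of $\psi$ admitting a solution is closed, by compactness.

This set is also nowhere dense. Indeed, the solutions of the first equation form a compact nowhere dense set. In cases (i) and (ii) this follows from thinness. In case (iii) it holds after a small change of $\psi$ along the private edge of $w_1$. A small change along the private edge of the second word then makes the second equation fail on that set. We use here that a small homeomorphism can move one compact nowhere dense subset of an interval off another, and that a homeomorphism can be perturbed to have no fixed point in such a subset. Baire's theorem gives (a).

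A class with non-trivial stabiliser either meets $Z$ or gives rise to an unmarked cycle. The classes meeting $Z$ are covered by countably many homeomorphic images of subsets of $Z$, so their union is meagre. The word of a cycle uses each of its edges once. For generic $\psi$ it therefore moves every point of a prescribed countable dense set at which it is defined. Its fixed set is then nowhere dense, and (b) follows. ∎

### 3.3. Folding

A *thin quotient* of $\Lambda$ is an equivariant surjective local homeomorphism onto a simply connected 1-manifold on which $\Gamma$ acts thinly.

**Lemma 3.3.** *Let $\Gamma$ act thinly on a simply connected 1-manifold $\Lambda$. Let $v$ be a cataclysm with stabiliser $H$, and let $y\in v$. If $\Gamma_y$ is neither trivial nor maximal cyclic in $H$, then $\Lambda$ has a thin quotient which is not injective.*

*Proof.* We may assume that $v$ is upward. Write $\Gamma_y=\langle t^n\rangle$ with $t\in H$ and $n\ge2$. Choose $z>y$ so close to $y$ that $z$ and $t^nz$ are comparable. The $\langle t^n\rangle$-translates of $[y,z)$ are nested, so their union $u$ is a $t^n$-invariant half-open interval with initial point $y$.

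Let $u'$ be a copy of $u$ on which $t$ acts by an $n$th root of $t^n|_u$ with the same fixed points. The action on $\Lambda\sqcup(\Gamma\times_{\langle t\rangle}u')$ is thin. Apply Lemma 3.2 with $\delta=t^n$, $J=u$ and $J'=u'$, and restrict the resulting relation $\sim$ to $\Lambda$. We have $y\sim ty\ne y$. It remains to show that $\Lambda/{\sim}$ is a simply connected 1-manifold.

Call the translates of $u$ *rays*. Each point is the initial point of at most one ray. The rays fall into *bundles* $\{gt^iu:0\le i<n\}$. The rays of a bundle start at distinct points of the cataclysm $gv$, and each of them is identified with $gu'$.

A *step* passes from a point on one ray to the corresponding point on another ray of the same bundle. Distinct equivalent points are joined by a *reduced* chain of steps, meaning one in which consecutive steps use different bundles.

**Claim.** *The ends of a non-empty reduced chain are distinct and incomparable.*

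Take a shortest counterexample. Partially order the upward cataclysms by declaring one lower than another if one of its points lies below the points of the other. Let $w$ be minimal among the cataclysms at which the steps of the chain are based.

Consider a step based at a different cataclysm. Its ends are joined by a path that descends one ray, passes just below that cataclysm, and ascends the other ray. By minimality, this path can be taken to avoid any given $x\in w$. So such a step neither enters nor leaves $\Lambda^+(x)$.

Suppose that exactly one step is based at $w$. Then the chain starts in $\Lambda^+(x)$ and ends in $\Lambda^+(x')$, for distinct $x,x'\in w$. An interval meeting both sets would contain both $x$ and $x'$, which is impossible.

Otherwise, take two successive steps among those based at $w$. The first ends on the ray starting at some $x\in w$. The intervening steps remain in $\Lambda^+(x)$, so the second starts on that same ray. The intervening chain is non-empty, because the original chain is reduced, and its ends lie on one ray. It is a shorter counterexample. This proves the claim.

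Each identification of two rays extends, by the identity below their cataclysm, to a homeomorphism $\chi$ of open intervals. Hence the quotient map $q$ is open. By the claim it is injective on intervals, so $\Lambda/{\sim}$ is a 1-manifold.

Finally, lift $q$ to a map $\sigma$ into a covering space of $\Lambda/{\sim}$. For each $\chi$, the lifts $\sigma$ and $\sigma\chi$ agree below the cataclysm, and so they agree on the whole interval. Thus $\sigma$ descends to a section of the covering, and the quotient is simply connected. ∎

### 3.4. Ordering the quotient

*Proof of Theorem 3.1.* We first find a maximal thin quotient. Consider a chain of equivalence relations defining thin quotients. For intervals $I,J$ from a countable basis, the points of $I$ equivalent to a point of $J$ form an open set that increases along the chain, and each such point has only one partner in $J$. Hence some countable subchain has the same union.

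The union is an open relation and is injective on intervals, so its quotient is a 1-manifold. A lift of the quotient map to a covering space factors through every intermediate quotient. It therefore descends to a section, and the quotient is simply connected. The stabilisers are increasing unions of cyclic subgroups of $\Gamma$, so they are cyclic. The points with non-trivial stabiliser form a countable union of meagre sets.

By Zorn's lemma we may therefore replace $\Lambda$ by a maximal thin quotient. The hypothesis on elements with $gx>x$ persists.

Let $v$ be a cataclysm with stabiliser $H$. Then $H$ has infinite index, since otherwise some element of $H$ would move a point of $v$ upwards. By Lemma 3.3, the stabiliser of each point of $v$ is trivial or maximal cyclic in $H$. By Lemma 2.1(1), each $H$-orbit in $v$ has an invariant total order. Ordering the set of orbits arbitrarily gives an invariant total order on $v$. Choose these orders $\Gamma$-equivariantly.

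Any finite subset of $\Lambda$ lies in a connected finite union $U$ of open intervals, and $U$ has finitely many non-separated points. For each upward cataclysm of $U$, end the common lower interval at a new vertex, and join that vertex to each point of the cataclysm by an upward edge. Treat the downward cataclysms symmetrically. This turns $U$ into a finite oriented tree, whose vertices we take to include the given finite set.

At each vertex, order the outgoing edges before the incoming ones. Where there are several edges of one kind, use the order on the corresponding cataclysm. For distinct vertices $x,y$, define $\tau(x,y)$ by summing the following terms along the path from $x$ to $y$:

- $+1$ for each edge traversed forwards, and $-1$ for each edge traversed backwards;
- at each interior vertex, $+1$ if the edge of arrival precedes the edge of departure, and $-1$ otherwise.

By [DS, Theorem 3], the relation $\tau(x,y)>0$ is a total order on the vertices.

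With our convention, a monotone stretch of the path contributes $\pm1$ in total, however it is subdivided. So $\tau(x,y)$ is the sum of the directions of the maximal monotone stretches and the signs of the turns at cataclysms. In particular, it does not depend on $U$.

We obtain a $\Gamma$-invariant total order on $\Lambda$. By thinness some orbit is free, and this orbit left-orders $\Gamma$. ∎

## 4. Foliations and thin actions

**Theorem 4.1.** *Let $W$ be a closed orientable hyperbolic 3-manifold with a co-oriented topological foliation $\mathcal F$ that has no compact leaf. Then $\Gamma=\pi_1(W)$ is left-orderable.*

We may assume that the leaves are smooth [Ca], and we fix a smooth transverse flow. Every non-compact leaf meets a closed transversal. We also use Novikov's theorem in its topological form [So]. If every leaf meets a closed transversal, then leaves are $\pi_1$-injective, closed transversals are essential, and the leaf space of the universal cover is a simply connected 1-manifold.

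### 4.1. Attracting tubes

A *tube* is a solid torus $S^1\times[-1,1]\times[-1,1]$, with essential core and with last factor along the flow, which is foliated as follows. The foliation is the product of the middle factor with a foliation of the annulus $S^1\times[-1,1]$. The latter is transverse to the boundary and has return map $[-1,1]\to(-1,1)$.

A tube has two *side faces*, tangent to the flow. Its *top* and *bottom faces* are foliated by arcs.

**Lemma 4.2.** *After a Denjoy blow-up there are finitely many disjoint tubes, with closed complement $W_0$, such that every leaf of $\mathcal F|_{W_0}$ meets a side face and meets a closed transversal lying in the interior of $W_0$.*

*Proof.* There are only finitely many minimal sets $\mathcal M_j$ [Bo, Lemma 2.13]. Each is an essential lamination. Only the 3-torus contains an essential lamination by planes [Li1, Proposition 4.2], so some leaf $L_j\subset\mathcal M_j$ contains an essential simple closed curve $\gamma_j$.

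On each side of $\gamma_j$ in $L_j$, choose a nearby point and a closed transversal through it that misses all the $\gamma_i$. We will build the $j$th tube in a very thin neighbourhood of $\gamma_j$. The transversals then miss the tubes. Moreover, every leaf of a side face is joined to one of them in $W_0$, by a path parallel to a short arc in $L_j$. The preimages of these transversals serve the same purpose after blowing up.

Since $L_j$ is non-compact, $\mathcal M_j$ accumulates on $\gamma_j$ from some side, say from above. Let $h$ be the holonomy of $\gamma_j$, with $L_j$ at level $0$. After possibly reversing $\gamma_j$, either $h(x)<x$ for arbitrarily small $x>0$, or $h$ is the identity just above $0$.

A non-compact leaf has free fundamental group. We can therefore blow it up with holonomy under which a prescribed essential curve moves some point of the inserted interval in a prescribed direction [KR, §5]. Blow up $L_j$ so that $\gamma_j$ moves an inserted point upwards. In the second case, also blow up a leaf at a small level $x>0$, distinct from the other chosen leaves, so that the curve parallel to $\gamma_j$ moves an inserted point downwards.

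In both cases the new holonomy maps a compact interval into its own interior, and this interval contains the preimage of $(0,x)$. This produces the tube.

Every original leaf accumulates on some $\mathcal M_j$, so it crosses the corresponding interval $(0,x)$. Every new leaf maps onto an original leaf. Hence every new leaf meets a tube, and every leaf of $\mathcal F|_{W_0}$ meets a side face. ∎

### 4.2. A generic foliation of the complement

**Lemma 4.3.** *There is a foliation $\mathcal G$ of $W_0$, transverse to the flow and equal to $\mathcal F$ near the top and bottom faces, which satisfies the conclusion of Lemma 4.2 and the following.*

(1) *Every leaf has cyclic or trivial fundamental group, and the non-simply-connected leaves form a meagre set.*

(2) *On each side face, the fixed points of the return map form a Cantor set. Between any two of its gaps there are gaps on which points move up and gaps on which they move down.*

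*Proof.* Let $E$ be a thin neighbourhood of the top and bottom faces, which the leaves meet in half-discs. Consider the topological foliations of $W_0$ that are transverse to the flow and equal to $\mathcal F$ on $E$. In a finite atlas of flow boxes, such a foliation is given by continuous families of increasing homeomorphisms. Under uniform convergence they form a Baire space.

We work in a small neighbourhood of $\mathcal F$ in this space. By compactness, the conclusion of Lemma 4.2 holds throughout such a neighbourhood. Compactness also shows that every point of a leaf lies within a bounded number of plaques of that leaf's boundary.

A *box* is a product $S\times[-1,1]\subset W_0\setminus E$ along the flow, where $S$ is a compact connected surface that meets the side faces in arcs of $\partial S$. A *section* is a graph over $S$, with values in $[-\frac12,\frac12]$, which lies in a leaf. The sections of a box form a compact ordered set, which we identify with a subset $Z$ of one fibre.

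A *dual pair* $(a,\ell)$ consists of a loop $a$ and an embedded arc $\ell$ that crosses $a$ once and has both ends on side faces. By approximation, there is a countable family of boxes, with marked dual pairs, such that any one or two dual pairs in a leaf can be isotoped onto the marked pairs in a section of one of them.

Let $(a,\ell)$ be a dual pair in a box, and let $h_a$ be the holonomy of $a$, defined near $Z$. We can cut the foliation along flow rectangles over $\ell$, at levels near $Z$, and reglue by a small homeomorphism. This composes $h_a$ with an arbitrary small homeomorphism supported near $Z$. It does not change the holonomy of loops that miss $\ell$.

We claim that a generic foliation has the following two properties.

**(G1)** A box with two dual pairs $(a,\ell)$ and $(b,m)$, where $\ell\cap m=a\cap m=b\cap\ell=\emptyset$, has no section.

**(G2)** In a box with a dual pair $(a,\ell)$, every neighbourhood of a section contains four points which $h_a$ moves alternately up and down.

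Having no section is an open condition. To see that it is dense in (G1), first perturb along $\ell$ so that $h_a$ has finitely many fixed points near $Z$. Then perturb along $m$ so that $h_b$ moves all of them. Small perturbations create no sections away from $Z$.

For (G2), require only that the four points occur within $1/n$ of each section. This condition is open, by compactness of $Z$. It is dense, because we can insert such alternations near each point of a finite $1/2n$-dense subset of $Z$. Baire's theorem gives a foliation $\mathcal G$ satisfying (G1) and (G2).

Let $L$ be a leaf of $\mathcal G$ that is not simply connected, and take an essential simple closed curve in it. Suppose that the curve bounds a region missing $\partial L$. That region is compact, by the bound on the distance to $\partial L$, and so it contains a non-separating curve. Thus we can always choose an essential curve such that both of its sides can be joined to $\partial L$ in its complement. This gives a dual pair $(a,\ell)$, which we push off $E$.

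If $\pi_1(L)$ is not cyclic, the surface obtained by cutting along $\ell$ is connected and not simply connected. Repeating the argument gives a second arc $m$, whose ends we slide off the two copies of $\ell$. The complement of $\ell\cup m$ is connected, so we can choose dual loops as in (G1). This is a contradiction, and hence $\pi_1(L)$ is cyclic.

By (G2), the set of sections of each box with a dual pair is nowhere dense. This proves (1).

Finally, let $c$ be a closed leaf of a side face, lying in a leaf $L$. If $\partial L=c$, then $L$ is compact, and by (1) it is a disc. This is impossible, since $c$ is essential in $W$. So there is an arc from $c$ to another component of $\partial L$, and (G2) applies to a loop parallel to $c$. Thus the return map has four alternations of sign arbitrarily near each of its fixed points. Its fixed set consequently has no interior and no isolated point, and (2) follows. ∎

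### 4.3. Refilling the tubes

*Proof of Theorem 4.1.* Lift a tube to $\widetilde W$, and let $\langle\delta\rangle$ be the stabiliser of the lift. The leaves of each of its two side strips form a line on which $\delta$ acts. Let $J$ and $J'$ be the convex hulls of the fixed sets of $\delta$ in these two lines. The leaves outside $J$ and $J'$ are those that run into the top or bottom face, and the arcs in those faces pair them off.

By Lemma 4.3(2), a back-and-forth argument matches the gaps of the two Cantor sets, preserving their order and their direction of motion. Hence there is a $\delta$-equivariant homeomorphism $\phi:J\to J'$.

Any $\delta$-equivariant homeomorphism $\psi:J\to J'$ extends the pairing of the outer leaves to a pairing of all leaves. Paired leaves are graphs over the same interval in the lifted circle factor. Interpolating linearly between them across the middle factor foliates the tube. Doing this in every tube extends $\mathcal G$ to a foliation $\mathcal G_\psi$ of $W$.

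Every leaf of $\mathcal G_\psi$ meets $W_0$, and hence meets a closed transversal. By Novikov's theorem, the leaf space $\Lambda_\psi$ of its lift to $\widetilde W$ is a simply connected 1-manifold. The closed transversals show that every point of $\Lambda_\psi$ is moved upwards by some element of $\Gamma$.

Let $\Lambda_0$ be the leaf space of the lift of $\mathcal G$ to the preimage of $W_0$ in $\widetilde W$. No transversal meets a lifted leaf twice, so $\Lambda_0$ is a 1-manifold and contains the intervals $J,J'$. The action on $\Lambda_0$ is thin, by Lemma 4.3(1).

The space $\Lambda_\psi$ is exactly the quotient of $\Lambda_0$ by the relation in Lemma 3.2. That lemma lets us choose the maps $\psi$ so that the action on $\Lambda_\psi$ is thin. Theorem 3.1 now applies. ∎

## 5. From peripheral convexity to foliations

**Proposition 5.1.** *Let $M$ be a hyperbolic knot manifold of tunnel number one in which $P$ is relatively convex. For all but finitely many rational slopes $\alpha$, either $b_1(M(\alpha))>0$ or $M(\alpha)$ has a co-oriented foliation with no compact leaf.*

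The proof occupies this section.

### 5.1. Heights

Give $M$ a handle decomposition with one 0-handle, two 1-handles and one 2-handle, so that $G=\langle a,b\mid r\rangle$. Choose the meridian discs of the handlebody to meet the attaching curve in as few points as possible. Then $r$ is cyclically reduced, since a cancelling pair of letters would give an arc along which a disc could be surgered to lower this number. Both generators occur in $r$, because $G$ is freely indecomposable.

Label the 0-handles of $\widetilde M$ by the elements of $G$. The *vertices* of a handle of $\widetilde M$ are the 0-handles it meets, and a 0-handle is its own vertex. By Weinbaum's theorem [We], no non-empty proper subword of $r$ is trivial in $G$. So each lifted 2-handle passes through each of its vertices exactly once.

There are finitely many elements $g^{-1}h$ with $g,h$ distinct vertices of one handle. Exclude every slope $\alpha$ for which one of these elements is conjugate to a power of $\alpha$. Since $P$ is malnormal, this excludes finitely many slopes. Fix any other rational slope $\alpha$.

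Choose a $G$-invariant total order on $G/P$. Let $P$ act on a line by translations, with kernel $\langle\alpha\rangle$, and order $G\times_P\mathbb R$ lexicographically. Realise this ordered set as a dense union of disjoint open intervals in $\mathbb R$, which we call *blocks*. The action of $G$ extends continuously to $\mathbb R$. A point in a block has stabiliser conjugate to $\langle\alpha\rangle$.

The fibration of $\partial M$ by circles of slope $\alpha$ lifts to an equivariant map $\theta:\partial\widetilde M\to\mathbb R$. It sends each boundary plane onto its block.

Let $K$ be the compact union of all handles having $1$ as a vertex. Let $m=\theta(p_0)$ be the minimum of $\theta$ on $K\cap\partial\widetilde M$, and let $I$ be the block containing $m$. Choose $y\in I$ with $y<m$, and give the vertex $g$ the *height* $gy$.

The vertices of any one handle have distinct heights, by the choice of $\alpha$. By the choice of $y$ and equivariance,
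$$gy<\theta(p)\quad\text{whenever }p\in\partial\widetilde M\text{ lies in a handle with vertex }g.\tag{5.1}$$

### 5.2. Tiles

Let $F$ be the union of the handles whose highest vertex is $1$. The translates $gF$ tile $\widetilde M$, and we give $gF$ the height $gy$. When two handles meet, the vertices of one are among the vertices of the other. So distinct tiles that meet have different heights.

**Lemma 5.2.** *The tile $F$ is a ball, and it meets the union of the lower tiles in a disc $R_-$.*

*Proof.* Exactly one of $ay,a^{-1}y$ is below $y$, and likewise for $b$. Thus $F$ consists of the 0-handle $1$, two 1-handles $e_a,e_b$ descending from it, and one 2-handle.

The 2-handle visits $1$ once, and it enters and leaves along distinct descending 1-handles. These must be $e_a$ and $e_b$. It therefore meets the rest of $F$ in a single band, and so $F$ is a ball.

The intersection of $F$ with the lower tiles consists of the lower feet of $e_a$ and $e_b$, together with the complementary band of the attaching annulus. This band joins the two feet, so the union is a disc. ∎

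### 5.3. The foliation

For $p\in\widetilde M$, let $f_-(p)$ be the least height of a tile containing $p$. Let $f_+(p)$ be the greatest such height if $p$ is an interior point, and put $f_+(p)=\theta(p)$ if $p\in\partial\widetilde M$. Define
$$\widehat M=\{(p,t):f_-(p)\le t\le f_+(p)\}\subset\widetilde M\times\mathbb R.$$
By (5.1), this space is obtained by thickening the boundaries of the tiles to vertical intervals. The group $G$ acts on it diagonally.

Let $A_t$ be the union of the tiles of height less than $t$. It is a union of handles that is closed under attachment, and hence it is a 3-manifold. Away from the sets $gF\times\{gy\}$, the level sets of $t$ foliate $\widehat M$. The level set at $t$ is $\partial A_t$ with the region $\{\theta<t\}$ of $\partial\widetilde M$ removed. This foliation is transverse to the boundary of $\widehat M$, which is the graph of $\theta$.

Near $F\times\{y\}$, the levels just below $y$ run along $R_-$. The levels just above $y$ run along the complementary disc $R_+\subset\partial F$. By Lemma 5.2 we can collapse $F\times\{y\}$ to a disc, along arcs running from $R_-$ to $R_+$. The foliation then extends across this disc as a product.

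Perform this collapse equivariantly and divide by $G$. Both the vertical projection and the collapse have arcs and points as fibres, so the resulting manifold is homeomorphic to $M$ [Si]. We obtain a co-oriented foliation of $M$ that meets $\partial M$ in circles of slope $\alpha$. Capping these circles with discs gives a foliation of $M(\alpha)$.

### 5.4. There is no compact leaf

Let $\Delta\subset M$ be the disc obtained from $F$. It lies in a leaf. The rest of $M$ is covered by vertical arcs. Each is a positive transversal running from $\Delta$ either to $\Delta$ or to $\partial M$.

Let $S$ be the union of $\Delta$ and the arcs of the first kind. Every leaf that meets $S$ meets a closed transversal. The preimage of $S$ in the universal cover is connected, so $\pi_1(S)\to G$ is onto.

The point $p_0$ lies in a handle with vertex $1$. By (5.1), the tile containing this handle has height in $[y,m)$. Hence there is a vertical path $\beta$ from $\Delta$ to $\partial M$ that has a lift all of whose levels lie in the block $I$.

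Suppose that $b_1(M(\alpha))=0$ and that $L$ is a compact leaf. Then $L$ separates, so it meets no closed transversal. The core of the filling torus is a closed transversal, and therefore $L$ lies in the interior of $M$. Also $L\cap S=\emptyset$.

Thus $L$ meets an arc from $\Delta$ to $\partial M$. It does so only once, since it is separating and co-oriented. So $L$ bounds a submanifold $Q\subset\operatorname{int}M$ that contains $S$.

A vector field transverse to the foliation is nowhere zero on $Q$ and points outwards along $L$. Hence $\chi(L)=2\chi(Q)=0$, and $L$ is a torus.

The leaf $L$ must also cross $\beta$. A lift of $L$ therefore lies at a level in $I$, and the stabiliser of that level is cyclic. It follows that $L$ is compressible in $M$. By irreducibility, $Q$ is a solid torus or lies in a ball. Both possibilities contradict the surjectivity of $\pi_1(Q)\to G$. This proves Proposition 5.1. ∎

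**Remark 5.3.** Tunnel number one is used only to obtain handles with distinct vertices and to prove Lemma 5.2. With one 0-handle, $n$ 1-handles and $n-1$ 2-handles, each visiting its vertices once, the surface $R_-$ consists of $n$ discs and $n-1$ bands. The whole argument goes through whenever this surface is connected. For $n>2$ it need not be connected, and we do not show how to choose a decomposition for which it is.

## 6. Order-detection and gluing

We use the following facts from [BC].

- If $\pi_1(M(\alpha))$ is left-orderable, then $\alpha$ is order-detected [BC, Corollaries 1.10 and 8.3].
- The set $\mathcal D_{ord}(M)$ is non-empty and closed [BC, §7.2].
- A boundary-cofinal order order-detects the slope that it weakly order-detects [BC, Proposition 7.7].

*Proof of Theorem 1.1.* By Proposition 2.2, $P$ is relatively convex. For all but finitely many $\alpha$, the filling $M(\alpha)$ is hyperbolic, by Thurston's Dehn surgery theorem, and satisfies the conclusion of Proposition 5.1. If $b_1(M(\alpha))>0$, its group is left-orderable by [BRW, Theorem 1.1]. Otherwise it is left-orderable by Theorem 4.1.

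These slopes are order-detected, and they are dense in $\mathcal S(M)$. Since $\mathcal D_{ord}(M)$ is closed, it equals $\mathcal S(M)$. ∎

*Proof of Theorem 1.2.* If every left-order is boundary-cofinal, the two sets agree by the third fact above. Otherwise both equal $\mathcal S(M)$, by Theorem 1.1. ∎

*Proof of Theorem 1.3.* In case (1), every slope on $\partial M_1$ is order-detected and at least one slope on $\partial M_2$ is. The gluing theorem applies.

In case (2), a left-order on $\pi_1(W)$ restricts to orders on the two sides, and these weakly order-detect matching slopes. By Theorem 1.2 and the hypothesis on $M_2$, matching weakly order-detected slopes are order-detected. The gluing theorem completes the cycle of implications. ∎

*Proof of Corollary 1.4.* Let $t>0$ be a root of the Alexander polynomial. Then $t\neq1$, and by [dR] the knot group has a non-abelian action on $\mathbb R$ by affine maps in which the meridian is a dilation by $t$. The group $P$ commutes with this dilation, so it fixes its centre. There is no global fixed point, because the image is non-abelian. By [BC, Proposition 6.2], some left-order is not boundary-cofinal.

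If the group is bi-orderable, choose $1\neq p\in P$. The centraliser of $p$ is $P$, so $gP\mapsto gpg^{-1}$ is injective and induces an invariant order on $G/P$; compare [BC, Example 7.1] and [Ha]. Proposition 2.2 again gives an order that is not boundary-cofinal.

In both cases Theorem 1.1 applies. ∎

*Proof of Proposition 1.5.* The first assertion follows from Proposition 2.2 and (B).

If $\mathcal D_{ord}(M)=\mathcal D^{wk}_{ord}(M)$, the converse of the gluing theorem holds for $M\cup_fM$, by restricting orders as in the proof of Theorem 1.3.

Now suppose that the two sets differ. Then some left-order is not boundary-cofinal, and $D=\mathcal D_{ord}(M)$ is a proper closed subset of $\mathcal S(M)$. Choose a hyperbolic element of $SL_2(\mathbb Z)$ whose two fixed slopes lie outside $D$. A sufficiently high power $f$ of this element satisfies $f(D)\cap D=\emptyset$. By the first assertion $\pi_1(M\cup_fM)$ is left-orderable, so the converse fails for this gluing. ∎
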